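# Every highly connected digraph has a highly connected orientation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jackson and Thomassen conjectured in 1989 that every $2k$-strong digraph has a spanning $k$-strong oriented subdigraph. It has been open whether any function of $k$ suffices in place of $2k$, even for $k=2$. We prove that $O(k^2)$ suffices for all digraphs. For undirected graphs we obtain the optimal order of magnitude: every $60k$-connected graph has a $k$-strong orientation, and every $15tk$-connected graph has $t$ edge-disjoint spanning $k$-connected subgraphs. The best previous bounds for these two undirected problems were quadratic in $k$.

## 1. Introduction

Graphs are finite and simple. Digraphs have no loops or parallel arcs, but may have *digons*, that is, pairs of opposite arcs. A digraph without digons is *oriented*. An *orientation of a digraph* is obtained by deleting one arc from each digon. A digraph is *$k$-strong* if it has more than $k$ vertices and remains strongly connected after deleting any set of fewer than $k$ vertices.

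Let $f(k)$ be the least integer, if there is one, such that every $f(k)$-strong digraph has a $k$-strong orientation. Let $g(k)$ be the least integer such that every $g(k)$-connected graph has a $k$-strong orientation. Then $f(k)\ge g(k)\ge 2k$. Jackson and Thomassen [16] conjectured that $f(k)=2k$. The analogous statement for arc-connectivity is true, by Nash-Williams [14] for graphs and by Frank [6] and Jackson [11] for digraphs.

### Previous results

**Digraphs.** The equality $f(1)=2$ follows from Boesch and Tindell [5]. Even the existence of $f(2)$ has been open [3, 18, 19]. For special classes, the following connectivities are known to suffice:

- $3k-2$ for locally semicomplete digraphs [10] and quasi-transitive digraphs [2], when $k\ge2$;
- $4k+1$ for extended semicomplete digraphs and $5k$ for semicomplete split digraphs, by Zhou, Bang-Jensen, Zhou and Yan [19].

There are also results for split digraphs [18] and for dense digraphs [3].

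**Graphs.** Jordán [13] proved $g(2)\le18$, and Thomassen [17] proved $g(2)=4$. Garamvölgyi, Jordán, Király and Villányi [9] used rigidity theory to prove $g(k)\le320k^2$. Bai, Bang-Jensen and Yan [1] improved this to $(8+o(1))k^2$. Improving another result of [9], they also proved that every $tk(k+1)$-connected graph has $t$ edge-disjoint spanning $k$-connected subgraphs.

### New results

Throughout, $k$ and $t$ are positive integers.

**Theorem 1.** *Every $10240k^2$-strong digraph has a $k$-strong orientation. In particular, $f(k)$ exists for every $k$.*

**Theorem 2.** *Every $60k$-connected graph has a $k$-strong orientation. Hence $g(k)=\Theta(k)$.*

**Theorem 3.** *Every $15tk$-connected graph has $t$ edge-disjoint spanning $k$-connected subgraphs.*

Theorem 3 is optimal up to the constant, since minimum degree $tk$ is necessary. It implies that every $30k$-connected graph $G$ has a spanning tree $T$ such that $G-E(T)$ is $k$-connected. This gives a linear bound in a problem of Kriesell, for which the previous bound was $k(k+1)+2$ [1].

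We do not prove the exact conjecture $f(k)=2k$, and we have not optimized the constants.

### Method and credit

The proof of Theorem 1 has two parts. In Section 3, a parity argument orients digraphs in which every vertex lies in a bounded number of digons. In Section 4, two rounds of iterative rounding reduce an arbitrary highly connected digraph to one with at most ten digons at each vertex. Section 5 proves Theorems 2 and 3 by rounding a different linear program. No rigidity theory is used.

Iterative rounding and relaxation are due to Jain [12] and Singh and Lau [15]. Our counting arguments draw on Bansal, Khandekar and Nagarajan [4] and, for bisets, on Fukunaga, Nutov and Ravi [8]. The two linear systems below, and the relation between them, come from Frank's work on rooted connectivity [7]. We follow [9] in combining an outward and an inward structure with a common root set. The proofs use only standard facts about connectivity, flows and polytopes.

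## 2. Bisets and uncrossing

All digraphs have vertex set $V$, with $n=|V|$, and we identify a digraph with its arc set. For a vector $x$ and a set $B$ of coordinates, write $x(B)=\sum_{e\in B}x_e$. Let $N_A^+(X)$ be the set of vertices outside $X$ that receive an arc of $A$ from $X$.

A *separation* is an ordered partition $(X,S,Y)$ of $V$ with $X,Y\neq\emptyset$; the set $S$ may be empty. Let $a_A(X,Y)$ be the number of arcs of $A$ from $X$ to $Y$. If $n>k$, then $A$ is $k$-strong exactly when every separation with $a_A(X,Y)=0$ has $|S|\ge k$. If $A$ is $K$-strong, then every separation satisfies
$$a_A(X,Y)\ge K-|S|, \tag{1}$$
because for $|S|<K$ the digraph $A-S$ is $(K-|S|)$-strong, and hence $(K-|S|)$-arc-strong.

A *biset* is a pair $P=(X_P,W_P)$ with $\emptyset\ne X_P\subseteq W_P\subseteq V$. Its *inner set* is $X_P$, and its *boundary* is $S_P=W_P\setminus X_P$. In a given digraph, put
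$$\delta(P)=\{uv: u\in X_P,\ v\notin W_P\},\qquad I(P)=\{uv:u\in X_P,\ v\in W_P\}.$$

Write $P\le Q$ if $X_P\subseteq X_Q$ and $W_P\subseteq W_Q$. When the inner sets meet, define $P\wedge Q$ and $P\vee Q$ by componentwise intersection and union. Checking one arc at a time gives
$$\begin{aligned}
\mathbf 1_{\delta(P)}+\mathbf 1_{\delta(Q)}&\ge \mathbf 1_{\delta(P\wedge Q)}+\mathbf 1_{\delta(P\vee Q)},\\
\mathbf 1_{I(P)}+\mathbf 1_{I(Q)}&\le \mathbf 1_{I(P\wedge Q)}+\mathbf 1_{I(P\vee Q)}.
\end{aligned}\tag{2}$$

Fix a positive integer $q$ and a set $R\subseteq V$ of size $q$. Define
$$h(P)=q-|S_P|-|X_P\cap R|,\qquad r(P)=q(|X_P|-1)+|S_P|.$$
Both functions are modular: $h(P)+h(Q)=h(P\wedge Q)+h(P\vee Q)$, and likewise for $r$.

For a nonnegative vector $x$ on the arcs and a positive integer $M$, consider the two systems
$$x(\delta(P))\ge M\,h(P)\quad\text{for all bisets }P, \tag{3}$$
$$x(I(P))\le r(P)\quad\text{for all bisets }P. \tag{4}$$
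A digraph is an *$M$-cover* if its all-ones vector satisfies (3).

**Lemma 4.** *Every $Mq$-strong digraph is an $M$-cover.*

*Proof.* If $h(P)>0$, then $R\not\subseteq W_P$, so $(X_P,S_P,V\setminus W_P)$ is a separation. By (1), $|\delta(P)|\ge Mq-|S_P|\ge Mh(P)$. ∎

Two bisets *cross* if they are incomparable and their inner sets meet. A family is *laminar* if no two members cross.

**Lemma 5 (uncrossing).** *Let $x\ge0$ satisfy (3), or respectively (4). Call a biset* tight *if its inequality holds with equality. Let $B$ be a set of arcs on which $x$ is positive, and let $\chi_P\in\mathbb R^B$ be the incidence vector of $\delta(P)\cap B$, or respectively $I(P)\cap B$.*

1. *If $P,Q$ are tight and their inner sets meet, then $P\wedge Q$ and $P\vee Q$ are tight, and $\chi_P+\chi_Q=\chi_{P\wedge Q}+\chi_{P\vee Q}$.*
2. *There is a laminar family of tight bisets whose vectors form a basis of $\operatorname{span}\{\chi_P:P\text{ tight}\}$.*

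*Proof.* Take the inner product of the relevant inequality in (2) with $x$. Feasibility and modularity force equality. Thus $P\wedge Q$ and $P\vee Q$ are tight, and that inequality is an equality on the support of $x$. This proves the first statement.

Let $\mathcal L$ be a maximal laminar family of tight bisets. Suppose that some tight $P$ has $\chi_P$ outside the span of the vectors of $\mathcal L$. Choose such a $P$ crossing as few members of $\mathcal L$ as possible. By maximality, $P$ crosses some $Q\in\mathcal L$.

Suppose $Z\in\mathcal L$ does not cross $P$. Since it does not cross $Q$ either, one of the following holds:

- $Z$ is above both $P$ and $Q$, or below both;
- $X_Z$ is disjoint from both inner sets;
- $Z$ is below one of them, and $X_Z$ is disjoint from the inner set of the other.

In each case $Z$ crosses neither $P\wedge Q$ nor $P\vee Q$. The biset $Q$ also crosses neither. Hence both cross fewer members than $P$ does, and their vectors lie in the span. By the first statement, so does $\chi_P$, a contradiction. Finally, choose a basis from the vectors of $\mathcal L$. ∎

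We regard a laminar family as a rooted forest, in which the parent of a member is the least member strictly above it. The children of a member have disjoint inner sets. The members whose inner sets contain a given vertex $v$ form a chain. If this chain is nonempty, its least member is the *home* of $v$.

## 3. Digraphs with few digons at each vertex

**Proposition 6.** *Let $M,L,\Delta$ be positive even integers. Let $D$ be a digraph in which every vertex lies in at most $\Delta$ digons and every separation satisfies*
$$M|S|+a_D(X,Y)\ge L.$$
*Then $D$ has an orientation in which every separation with no arc from $X$ to $Y$ satisfies $(M+\Delta)|S|\ge L$.*

*Proof.* Let $G$ be the undirected graph with one edge for each digon. Write $d_G(X)$ for the number of its edges with exactly one end in $X$. Let $A_0$ be the set of arcs in no digon, and put $N(X)=N^+_{A_0}(X)$. Call $X$ *proper* if $X\ne\emptyset$ and $X\cup N(X)\ne V$.

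We maintain a positive even weight $c(v)$ and a sign $\sigma(v)\in\{0,1,-1\}$ at each vertex. Initially $c\equiv M$ and $\sigma\equiv0$. Only vertices of odd degree in $G$ will receive nonzero signs. Let $T$ be the current set of odd-degree vertices with sign $0$; its size will always be even. Define
$$\varphi(X)=c(N(X))+d_G(X)+\sigma(X).$$
This function is submodular, since $c(N(X))=c(X\cup N(X))-c(X)$ is a weighted coverage function minus a modular function. Moreover,
$$\varphi(X)\equiv|X\cap T|\pmod 2. \tag{5}$$

Our invariant is
$$\varphi(X)\ge L\quad\text{for every proper }X. \tag{6}$$
It holds initially. Indeed, in the separation $(X,N(X),Y)$ every arc from $X$ to $Y$ lies in a digon, so $d_G(X)\ge a_D(X,Y)$.

**Claim.** *For every $v\in T$ there is $u\in T\setminus\{v\}$ such that (6) still holds after increasing $c(v)$ by $2$ and setting $\sigma(v)=1$, $\sigma(u)=-1$.*

To prove this, first increase $c(v)$. Let $\mathcal T$ be the family of proper sets $X$ with $v\notin X$ that now have $\varphi(X)=L$. Because of the increase, no $X\in\mathcal T$ has $v\in N(X)$.

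Suppose that $X,X'\in\mathcal T$ intersect. Then $X\cap X'$ is proper. So is $X\cup X'$, because $v$ belongs neither to it nor to $N(X\cup X')$. Submodularity and (6) give $X\cup X'\in\mathcal T$.

The maximal members of $\mathcal T$ are therefore disjoint. By (5), each contains an even number of vertices of $T$. Since $|T\setminus\{v\}|$ is odd, some $u\in T\setminus\{v\}$ lies in no member of $\mathcal T$. Assigning the two signs decreases $\varphi$ only on sets that contain $u$ and avoid $v$, and decreases it by one. Every such proper set had value at least $L+1$. This proves the claim.

Decompose $E(G)$ into closed trails and open trails so that the ends of the open trails are exactly the odd-degree vertices, each occurring once. For an odd-degree vertex $v$, let $v^*$ be the other end of its trail.

Choose $v_1\in T$ and apply the claim to obtain $u_1$. As long as $u_j^*\ne v_1$, apply the claim to $v_{j+1}=u_j^*$ to obtain $u_{j+1}$. This is possible: just before $u_j$ receives its sign, $v_1$ is the only signed vertex whose partner is unsigned, so $u_j^*\in T$. When $u_j^*=v_1$, start again with any remaining vertex of $T$.

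At the end, the two ends of every open trail have opposite signs. Orient each open trail from its positive end to its negative end, and orient each closed trail cyclically. Call the result $\vec G$. At every vertex, out-degree minus in-degree equals $\sigma$. Hence $d_G(X)+\sigma(X)$ is twice the number of arcs of $\vec G$ leaving $X$. Also, since $\Delta$ is even,
$$c(w)+2d^-_{\vec G}(w)=M+d_G(w)+|\sigma(w)|\le M+\Delta\qquad(w\in V).$$

Let $(X,S,Y)$ be a separation with no arc of $A_0\cup\vec G$ from $X$ to $Y$. Then $N(X)\subseteq S$, so $X$ is proper. Every arc of $\vec G$ leaving $X$ ends in $S$. Therefore
$$L\le\varphi(X)\le\sum_{w\in S}\bigl(c(w)+2d^-_{\vec G}(w)\bigr)\le(M+\Delta)|S|.\qquad∎$$

## 4. Reducing the number of digons

### 4.1. Two rank bounds

We bound the number of independent tight constraints of (3) in two ways, once using tails and once using heads.

**Lemma 7.** *Let $x\in[0,1]^A$ satisfy (3), and suppose that $B=\{e:0<x_e<1\}$ is nonempty. Let $\rho$ be the dimension of the span of the vectors $\chi_P\in\mathbb R^B$ of tight bisets.*

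*(a) If $U$ is the set of tails of arcs in $B$, then*
$$\rho<x(B)+|U|.$$

*(b) Suppose that every arc of $B$ lies in $\delta(P)$ for some tight $P$. Let $H$ be the set of heads of those arcs $uv\in B$ for which $vu\notin B$. Then*
$$\rho<2q\,x(B)+|H|.$$

*Proof.* We may assume $\rho>0$. Take a laminar basis $\mathcal L$ from Lemma 5, so that $|\mathcal L|=\rho$.

For $uv\in B$, consider the increasing chain of members whose inner sets contain $u$. Those with $uv\in\delta(P)$ form an initial segment of this chain. If the segment is nonempty, say that $uv$ *starts* at the home of $u$. Say also that it *stops* at the first member after this nonempty segment, if there is one. Each arc starts at most once and stops at most once. For $P\in\mathcal L$,
$$\chi_P-\sum_{P'\text{ child of }P}\chi_{P'}
=\mathbf 1_{\{\text{arcs starting at }P\}}-\mathbf 1_{\{\text{arcs stopping at }P\}}.$$

This vector is nonzero by linear independence. Its inner product with $x|_B$ is an integer, because the bisets are tight and $x$ is integral outside $B$. Consequently:

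> $(*)$ If no arc starts at $P$, the arcs stopping at $P$ have total weight at least $1$. If no arc stops at $P$, the arcs starting at $P$ have total weight at least $1$.

**(a)** There are at most $|U|$ members at which an arc starts. For a maximal member $Q$, the set $\delta(Q)\cap B$ is nonempty and its arcs never stop. By $(*)$, there are therefore fewer than $x(B)$ members at which no arc starts.

**(b)** By $(*)$, at most $x(B)$ members have no stopping arc. They include all the leaves, so the number $\ell$ of leaves is at most $x(B)$. At most $\ell-1$ members have two or more children. Deleting the forest edges from these members to their children divides $\mathcal L$ into at most $2\ell-1$ chains.

It remains to count members $P$ that have exactly one child $P'$ and have a stopping arc. Choose one such arc $uv$, and charge $P$ to $v$. We have
$$u\in X_{P'},\qquad v\in W_P\setminus W_{P'}.$$
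Thus distinct members of one chain are charged to distinct vertices. Let $Q$ be the top of the chain containing $P$. Then $v\in W_Q$, and there are two cases.

*Case 1: $v\in S_Q$.* Since $\chi_Q\ne0$ and $Q$ is tight, $h(Q)>0$. Hence $|S_Q|\le q-1$. There are at most $(q-1)(2\ell-1)$ charges of this kind.

*Case 2: $v\in X_Q$.* Every member of the chain strictly above $P'$ has only one child, and $v\notin X_{P'}$. So the home of $v$ lies in this chain, strictly above $P'$. In particular, $v$ receives at most one charge of this kind in the entire forest.

Every member whose inner set contains $v$ is above $P'$, so its inner set also contains $u$. Thus $vu$ lies in $\delta(Z)$ for no $Z\in\mathcal L$. The vectors of $\mathcal L$ span all tight vectors, so the hypothesis of (b) gives $vu\notin B$. Hence $v\in H$, and there are at most $|H|$ charges of this kind.

Altogether,
$$\rho\le x(B)+(\ell-1)+(q-1)(2\ell-1)+|H|<2q\,x(B)+|H|.\qquad∎$$

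### 4.2. Making two covers nearly disjoint

**Proposition 8.** *Let $A_1,A_2$ be digraphs on $V$, and let $M$ be a positive integer.*

*(a) If both are $4M$-covers, there are $M$-covers $F_i\subseteq A_i$ such that $F_1\cap F_2$ has maximum out-degree at most $3$.*

*(b) If both are $16qM$-covers, there are oriented $M$-covers $F_i\subseteq A_i$ such that $F_1\cap F_2$ has maximum in-degree at most $7$.*

*Proof.* Put $(\varepsilon,\theta)=(1/2,4)$ in case (a), and $(\varepsilon,\theta)=(1/(8q),8)$ in case (b). In both cases $A_1$ and $A_2$ are $(2M/\varepsilon)$-covers.

An *element* is a pair $(i,uv)$ with $uv\in A_i$. We define a graph of *conflicts* on the elements.

- For each $uv\in A_1\cap A_2$, a *cross conflict* joins $(1,uv)$ and $(2,uv)$. It is *owned* by $u$ in case (a), and by $v$ in case (b).
- In case (b) only, an *internal conflict* joins $(i,uv)$ and $(i,vu)$ whenever both exist. It has no owner.

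In case (a) the conflict graph is a matching. In case (b) each component is a subgraph of a four-cycle with two cross conflicts and two internal conflicts. In both cases it is bipartite.

We delete elements and conflicts step by step. An element is *live* if it lies in a remaining conflict. Let $\Pi$ be the polytope of nonnegative vectors $x$ on the remaining elements such that:

- $x_e=1$ if $e$ is not live;
- $x_e+x_{e'}\le\varepsilon$ for each remaining conflict $ee'$;
- for $i=1,2$, the restriction of $x$ to the remaining elements of $A_i$ satisfies (3).

Initially $\Pi\ne\emptyset$, as we can give every live element the value $\varepsilon/2$. Apply the following operations for as long as possible.

1. If some point of $\Pi$ has $x_e=0$, delete $e$ and its conflicts.
2. If a vertex owns at least one but fewer than $\theta$ remaining conflicts, delete those conflicts and keep their elements.

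Both operations keep $\Pi$ nonempty, because we may raise to $1$ the remaining elements that cease to be live. Operation 2 is applied at most once at each vertex. An internal conflict disappears only when one of its elements is deleted. So if no conflict remains at the end, the remaining elements form the required covers.

Suppose instead that conflicts remain and neither operation applies. Choose a vertex $x$ of $\Pi$ that minimizes the sum of the coordinates. Let $B_i$ be the set of live elements of $A_i$, and put $B=B_1\sqcup B_2$. We have $0<x_e\le\varepsilon<1$ for all $e\in B$. By minimality, each element of $B_i$ occurs in a tight constraint (3) for $A_i$, since otherwise its value could be decreased.

Let $\rho_i$ be the rank of the tight constraints (3) for $A_i$, restricted to $B_i$. Let $m\ge1$ be the number of components of the conflict graph on $B$. This graph is bipartite, so its conflict constraints have rank $|B|-m$. As $x$ is a vertex, its tight constraints span $\mathbb R^B$. Hence
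$$m\le\rho_1+\rho_2. \tag{7}$$
We now apply Lemma 7 to each nonempty $B_i$, with corresponding sets $U_i,H_i$. An empty $B_i$ contributes zero.

In case (a), there are exactly $m$ conflicts, so $x(B)\le m/2$. Each vertex of $U_i$ owns a conflict, and therefore owns at least four. Thus $|U_i|\le m/4$, and
$$\rho_1+\rho_2<\frac m2+2\cdot\frac m4=m.$$

In case (b), the elements of each component are covered by at most two of its conflicts. Hence $x(B)\le2\varepsilon m=m/(4q)$. If $(i,uv)$ is live and $(i,vu)$ is absent or not live, then $(i,uv)$ lies in a cross conflict owned by $v$. So every vertex of $H_i$ owns at least eight conflicts. There are at most $2m$ cross conflicts, which gives $|H_i|\le m/4$. Thus
$$\rho_1+\rho_2<2q\cdot\frac m{4q}+2\cdot\frac m4=m.$$

Both cases contradict (7). ∎

### 4.3. Proof of Theorem 1

Put $q=4k$, and fix any set $R$ of $q$ vertices. The given digraph $D$ is $640q^2$-strong. By Lemma 4, both $D$ and its reverse $D^{\mathrm{rev}}$ are $640q$-covers.

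Apply Proposition 8(a) to them to obtain two $160q$-covers. Then apply Proposition 8(b) to these covers. We obtain oriented $10$-covers
$$F_1\subseteq D,\qquad F_2\subseteq D^{\mathrm{rev}}$$
such that $F_1\cap F_2$ has maximum out-degree at most $3$ and maximum in-degree at most $7$.

Let $D'=F_1\cup F_2^{\mathrm{rev}}\subseteq D$. Since $F_1$ and $F_2$ are oriented, every digon of $D'$ consists of an arc of $F_1\cap F_2$ and its reverse. So each vertex lies in at most ten digons of $D'$.

Let $(X,S,Y)$ be a separation. One of $X,Y$ contains at most $2k$ vertices of $R$. If it is $X$, apply the cover inequality for $F_1$ to $(X,X\cup S)$. If it is $Y$, apply the inequality for $F_2$ to $(Y,Y\cup S)$. In either case,
$$a_{D'}(X,Y)\ge10(2k-|S|).$$

Proposition 6, with $M=\Delta=10$ and $L=20k$, gives an orientation of $D'$ in which every separation with no arc from $X$ to $Y$ has $|S|\ge k$. This is a spanning $k$-strong oriented subdigraph of $D$. Any orientation of $D$ containing it is $k$-strong. ∎

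## 5. Linear bounds for graphs

The extra factor of $k$ in Theorem 1 comes from Lemma 7(b). For graphs we avoid it by rounding system (4) instead. This introduces small errors in the out-degrees, which we then correct by reversing arcs.

Put $\mu(v)=q-1$ for $v\in R$, and $\mu(v)=q$ otherwise. Then
$$\mu(V)=q(n-1),\qquad r(P)=\mu(X_P)-h(P).$$

Call an oriented graph $F$ on $V$ a *$q$-frame* if
$$|F|=q(n-1),\qquad |I_F(P)|\le r(P)\ \text{ for all }P,\qquad d_F^+(v)\le\mu(v)+3\ \text{ for all }v.$$
Taking $P=(X,X\cup N_F^+(X))$ shows that a $q$-frame satisfies
$$\sum_{v\in X}d_F^+(v)\le q(|X|-1)+|N_F^+(X)|\qquad(\emptyset\ne X\subseteq V). \tag{8}$$

### 5.1. Packing frames

**Proposition 9.** *Every $3tq$-connected graph $G$ has $t$ edge-disjoint spanning subgraphs that can be oriented as $q$-frames, for any prescribed set $R$ of $q$ vertices.*

*Proof.* Let $A$ consist of both orientations of every edge of $G$.

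**A fractional solution.** By Lemma 4, the constant vector $1/(3t)$ on $A$ satisfies (3) with $M=1$. Among all vectors $0\le y\le1/(3t)$ that satisfy this system, choose one with least sum. We claim that $y(\delta^+(v))=\mu(v)$ for every $v$, where $\delta^+(v)$ is the set of arcs with tail $v$.

The constraint for $(\{v\},\{v\})$ gives $y(\delta^+(v))\ge\mu(v)$. For the converse we may assume $y(\delta^+(v))>0$. By minimality, every positive arc with tail $v$ lies in $\delta(P)$ for some tight $P$. The inner sets of these bisets all contain $v$. Their meet $P^*$ is tight by Lemma 5, and $\delta(P^*)$ contains all the positive arcs with tail $v$. Hence
$$y(\delta^+(v))\le h(P^*)\le\mu(v),$$
which proves the claim.

It follows that $y(A)=q(n-1)$ and
$$y(I(P))=\mu(X_P)-y(\delta(P))\le r(P).$$

**Rounding.** Consider vectors $x^1,\dots,x^t\in[0,1]^A$ subject to three kinds of constraints:

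- *Count constraints:* each $x^i$ satisfies (4), with equality for $P=(V,V)$.
- *Degree constraints:* $x^i(\delta^+(v))\le\mu(v)$ for all $i$ and $v$.
- *Edge constraints:* $\sum_i(x^i_{uv}+x^i_{vu})\le2/3$ for every edge $uv$ of $G$.

The choice $x^1=\dots=x^t=y$ is feasible. Repeatedly take a vertex $x$ of the current polytope and do the following:

1. Permanently fix all variables equal to $0$ or $1$.
2. Drop each degree constraint, at a vertex $v$, that has at most $\mu(v)+3$ positive variables.
3. Drop each edge constraint that has at most one positive variable.

The polytope stays nonempty, and eventually an iteration changes nothing. We show that $x$ is then integral.

Suppose not, and let $B\ne\emptyset$ be the set of fractional variables. The tight remaining constraints, restricted to $B$, span $\mathbb R^B$. Put $z=\mathbf 1-x$ on $B$.

For each $i$, take a laminar basis of the tight count constraints for $x^i$, restricted to its fractional variables. For each member $P$, let $C_P$ be the set of fractional variables of $x^i$ that lie in $I(P)$ but in $I(P')$ for no child $P'$ of $P$.

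The sets $I(P')$ of the children are disjoint subsets of $I(P)$. It follows that the sets $C_P$ are pairwise disjoint, that their incidence vectors span the same space as the basis, and that each $x(C_P)$ is an integer. They are nonempty by linear independence, so $x(C_P)\ge1$. Let $\mathcal C_1$ be the family of these sets for all $i$.

Let $\mathcal C_2$ consist of the sets of fractional variables of the remaining tight degree constraints. These sets are pairwise disjoint. Such a constraint has at least $\mu(v)+4$ positive variables, with sum $\mu(v)$. Thus $z(C)\ge4$ for $C\in\mathcal C_2$.

Define $\mathcal C_3$ in the same way from the remaining tight edge constraints. These sets are also pairwise disjoint. Each has at least two variables, with sum $2/3$. Thus $z(C)\ge4/3$ for $C\in\mathcal C_3$.

The incidence vectors of the three families span $\mathbb R^B$, so
$$|B|\le|\mathcal C_1|+|\mathcal C_2|+|\mathcal C_3|
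\le x(B)+\tfrac14z(B)+\tfrac34z(B)=|B|.$$
Equality in the first inequality means that these vectors are linearly independent. Since $x$ and $z$ are positive on $B$, equality in the second means that each family partitions $B$. But then the vectors of $\mathcal C_1$ and those of $\mathcal C_2$ have the same sum, a contradiction.

So $x$ is integral. Let $F_i$ be the support of $x^i$. Each edge of $G$ is used at most once in total, whether or not its constraint was dropped. Likewise, $d^+_{F_i}(v)\le\mu(v)+3$ for all $i$ and $v$. The count constraints were never dropped. Hence $F_1,\dots,F_t$ are the required frames. ∎

### 5.2. Proof of Theorem 3

Apply Proposition 9 with $q=5k$. It suffices to show that the underlying graph of each resulting frame $F$ is $k$-connected.

Let $(X,S,Y)$ be a separation with no arc of $F$ between $X$ and $Y$ in either direction. Apply (8) to $X$ and to $Y$, and use the degree bound on $S$. This gives
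$$\begin{aligned}
q(n-1)=|F|&\le\bigl(q(|X|-1)+|S|\bigr)+\bigl(q(|Y|-1)+|S|\bigr)+(q+3)|S|\\
&=q(n-2)+5|S|.
\end{aligned}$$
Hence $|S|\ge q/5=k$. ∎

### 5.3. Proof of Theorem 2

**Lemma 10.** *By reversing some arcs of a $q$-frame $F$, one can obtain an oriented graph $F'$ such that*
$$5\,|N^+_{F'}(X)|\ge q-|X\cap R|\qquad(\emptyset\ne X\subseteq V).$$

*Proof.* Put $b(v)=d_F^+(v)-\mu(v)$. Then $b(v)\le3$ and $b(V)=0$. By (8), every nonempty $X$ satisfies
$$b(X)\le|N_F^+(X)|-q+|X\cap R|\le|N_F^+(X)|. \tag{9}$$

Form a network with two nodes $v^-,v^+$ for each $v\in V$. It has an arc $v^-v^+$ of capacity $1$ for each $v$, and an arc $u^+v^-$ of infinite capacity for each $uv\in F$. Prescribe net outflow $b(v)$ at $v^+$, and net outflow $0$ at $v^-$.

Let $Z$ be a set of nodes that no arc of infinite capacity leaves, and put $X=\{v:v^+\in Z\}$. For every $v\in N_F^+(X)$, the arc $v^-v^+$ leaves $Z$. By (9), the capacity leaving $Z$ is at least its prescribed net outflow $b(X)$. The max-flow min-cut theorem therefore gives an integral flow with the prescribed net outflows.

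At most one unit passes through each $v^-$. So the flow defines a set $J\subseteq F$ with
$$d_J^-(v)\le1,\qquad d_J^+(v)-d_J^-(v)=b(v)\qquad(v\in V).$$
In particular, $d_J^+(v)\le4$. Reverse the arcs of $J$ to obtain $F'$. Then $d^+_{F'}(v)=\mu(v)$ for every $v$.

Given $X\neq\emptyset$, put $S=N^+_{F'}(X)$ and $P=(X,X\cup S)$. The reversal preserves the number of arcs inside $X$, and creates at most $4|S|$ arcs from $X$ to $S$. Thus
$$q|X|-|X\cap R|=|I_{F'}(P)|\le|I_F(P)|+4|S|\le q(|X|-1)+5|S|,$$
as required. ∎

Now let $G$ be $60k$-connected, and put $q=10k$. Proposition 9 gives two edge-disjoint $q$-frames $F_1,F_2$ with the same set $R$. Apply Lemma 10 to obtain $F_1',F_2'$. Orient $G$ so that it contains $F_1'$ and the reverse of $F_2'$, with the other edges oriented arbitrarily.

Let $(X,S,Y)$ be a separation with no arc from $X$ to $Y$. Then $N^+_{F_1'}(X)\subseteq S$ and $N^+_{F_2'}(Y)\subseteq S$. Hence
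$$10|S|\ge2q-|X\cap R|-|Y\cap R|\ge q=10k.$$
So the orientation is $k$-strong. ∎

## 6. What remains open

We now have
$$2k\le g(k)\le60k,\qquad 2k\le f(k)\le10240k^2.$$
The conjectured value $2k$ remains open for both functions, as does a linear bound for $f$. The latter would follow from our proof if the factor $16q$ in Proposition 8(b) could be replaced by an absolute constant.
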